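\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{ques}{Question}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bg}{\mathbf g}
\newcommand{\bK}{\mathbf K}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

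\title[Killing tensors on stationary spacetimes]{Killing tensors on asymptotically flat\\ stationary vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 83C20; Secondary 83C57, 70H06}

\begin{abstract}
We ask which isolated stationary gravitational fields have an analogue of Carter's constant. We show that an asymptotically flat stationary vacuum end of nonzero mass which carries an irreducible Killing tensor of rank two is isometric to a Kerr spacetime near infinity. Neither axial symmetry nor any algebraic condition on the tensor is assumed, and a conformal Killing tensor is enough. We also determine all conformal Killing tensors of rank two on every such end.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Carter-Kerr}, Carter discovered that the geodesics of the Kerr metric have a conserved quantity which is quadratic in the momentum and does not come from isometries. Walker and Penrose \cite{WP} interpreted it by means of the following notion.

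\begin{definition}
A symmetric $2$-tensor $\bK$ on a spacetime with metric $\bg$ is a {\em conformal Killing tensor} if
$$ \nabla_{(a}\bK_{bc)}=\bg_{(ab}\mathbf k_{c)} $$
for some $1$-form $\mathbf k$, and a {\em Killing tensor} if $\mathbf k=0$. It is {\em reducible} if it is the sum of a function times $\bg$ and a linear combination, with constant coefficients, of symmetric products of Killing vector fields.
\end{definition}

Thus $\bK$ is a conformal Killing tensor exactly when its value on the velocity is constant along every null geodesic. For a Killing tensor this holds along all geodesics. We only consider tensors of rank two.

Carter's constant makes the orbits around a Kerr black hole integrable, and much work has been done to find out which other gravitational fields have such a constant (see e.g. \cite{Will, MW, Brink, Markakis}). The basic question is:

\begin{ques}\label{ques-main}
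Is the Kerr metric the only asymptotically flat, stationary vacuum metric which admits an irreducible Killing tensor?
\end{ques}

The answers known to us require additional structure. Vacuum metrics with a separable Hamilton--Jacobi equation were studied in \cite{Carter-sep, CF, BF}, and Killing tensors with two double eigenvalues in \cite{HM}. If the tensor comes from a Killing spinor, then the Weyl tensor is algebraically special, and Kerr is characterized by the results of Mars \cite{Mars} and of B\"ackdahl and Valiente Kroon \cite{BVK}. Nonexistence has been shown within certain axisymmetric families, in some cases for higher rank \cite{MW, KM, Vollmer}. In Newtonian gravity there are examples with an arbitrary axisymmetric quadrupole moment, namely the potentials of two fixed centers at real or imaginary separation (cf. Will \cite{Will}). Mirshekari and Will \cite{MW} found that the Carter-like constant of these potentials is lost in the relativistic two-center solution of Bach and Weyl.

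We use the following asymptotic condition.

\begin{definition}\label{def-end}
A {\em stationary vacuum end} is a Ricci flat metric
$$ \bg=-f(dt+\theta)^2+f^{-1}\gamma $$
on $\R\times N$, where $N$ is the exterior of a ball in $\R^3$, and the function $f$, the $1$-form $\theta$ and the Riemannian metric $\gamma$ are defined on $N$ and satisfy
$$ f-1,\ \ \theta_i,\ \ \gamma_{ij}-\delta_{ij}=O(r^{-1}). $$
Here $r=|x|$, and throughout the paper $u=O(r^s)$ means that $|\p^ku|\le C_kr^{s-k}$ for all $k\ge0$. The {\em mass} of the end is $m=\frac1{8\pi}\lim_{r\to\infty}\int_{S_r}\p_rf$.
\end{definition}

Our main result answers Question \ref{ques-main} whenever the mass is not zero.

\begin{thm}\label{thm-main}
Suppose that a stationary vacuum end with $m\ne0$ admits a conformal Killing tensor which is not reducible on any set $\R\times\{r>R\}$. Then, near infinity, it is isometric to a Kerr spacetime with mass $m$ and nonzero angular momentum.
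\end{thm}

No second Killing vector field is assumed, and the tensor is not required to be invariant under $\p_t$. Nothing is assumed about the source of the field either. Accordingly the Kerr parameters are unrestricted, and the theorem applies to the exterior of a star as well as to that of a black hole. It is a consequence of the following classification.

\begin{thm}\label{thm-dim}
On a stationary vacuum end with $m\neq0$, let $\mathcal K$ be the space of conformal Killing tensors defined for large $r$, modulo function multiples of $\bg$. Every element of $\mathcal K$ is invariant under $\p_t$, and one of the following holds near infinity.
\begin{enumerate}
\item[(i)] The end is Schwarzschild, $\dim\mathcal K=10$, and all elements of $\mathcal K$ are reducible.
\item[(ii)] The end is Kerr with nonzero angular momentum, and $\dim\mathcal K=4$.
\item[(iii)] The end has a rotational Killing vector field $\eta$, and $\mathcal K$ is spanned by the three symmetric products of $\p_t$ and $\eta$.
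\item[(iv)] $\mathcal K$ is spanned by $\p_t\otimes\p_t$.
\end{enumerate}
\end{thm}

The strategy comes from the work of Miao and Tam \cite{MT} on static potentials. They control a solution of an overdetermined linear equation by an ODE argument, identify its leading term with a solution on flat space, and then play this leading term against the mass term of the metric. (For Killing vector fields see also Beig and Chru\'sciel \cite{BC}.) In \cite{MT} the last step takes place on the totally geodesic zero set of the potential. A Killing tensor provides no such surface, so we integrate along distant light rays instead, in the manner of Poincar\'e and Melnikov. As in \cite{MT}, the mass rules out most leading terms. We find that the surviving ones in turn restrict the multipole moments of the metric. The delicate moment is the quadrupole, where the Newtonian examples pass the test at first order in $m$. They are excluded in Proposition \ref{prop-quad} by the bending of light at second order. To go from asymptotic expansions to isometries we use the analyticity theorem of Beig and Simon.

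In Section 2 we compare two stationary vacuum ends and their light rays. In Section 3 we analyze time independent conformal Killing tensors near infinity. In Section 4 we treat the higher moments and the dependence on time, and prove Theorems \ref{thm-main} and \ref{thm-dim}.

\section{Asymptotic properties of stationary vacuum metrics}

From now on all ends have mass $m\ne0$, and all statements refer to large $r$. For an integer $k$, let $\cS^k$ be the class of functions (or tensors) with an asymptotic expansion $\sum_{j\le k}u_j$, where $u_j$ is smooth on $\R^3\setminus\{0\}$ and homogeneous of degree $j$, and the remainders are estimated in the sense of Definition \ref{def-end}.

Orient $N$ by the chart in use. By the vacuum equations, $d\theta=f^{-2}*_\gamma d\psi$ for a function $\psi$ tending to $0$. In terms of
$$ w=\frac{1-(f+i\psi)}{1+(f+i\psi)}, $$
the field equations read (see \cite[Chapter 18]{Exact})
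\be\label{eq-Ernst}
\Delta_\gamma w=-\frac{2\bar w\,\langle dw,dw\rangle_\gamma}{1-|w|^2},\qquad
\Ric(\gamma)=\frac{2\re(dw\otimes d\bar w)}{(1-|w|^2)^2}.
\ee
The pair $(\gamma,w)$ determines $\bg$ up to adding a function on $N$ to $t$. We need the following known result.

\begin{prop}[Beig--Simon \cite{BS, SB}; see also Kundu \cite{Kundu}]\label{prop-BS}
Let $\Omega=m^{-2}|w|^2/(1-|w|^2)$. One can add a point $\Lambda$ at infinity to $N$, with a chart around it, so that the metric $\tilde\gamma=\Omega^2\gamma$ and the functions $\Omega$ and $\tilde w=\Omega^{-1/2}w$ are real analytic near $\Lambda$. At $\Lambda$ one has $\Omega=0$, $d\Omega=0$ and $\tilde\nabla^2\Omega=2\tilde\gamma$.
\end{prop}

If $y$ are normal coordinates of $\tilde\gamma$ at $\Lambda$, we call $x=y/|y|^2$ an {\em inverted normal chart}.

\begin{lma}\label{lma-analytic}
Let $(\gamma,w)$ and $(\gamma',w')$ be ends of the same mass, written in inverted normal charts, and let $R\in O(3)$. Suppose that for each $k$ there is a diffeomorphism $\Phi_k(x)=Rx+O(1)$ such that $\Phi_k^*\gamma'-\gamma$ and $\Phi_k^*w'-w$ are $O(r^{-k})$. Then $R^*\gamma'=\gamma$ and $R^*w'=w$.
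\end{lma}

\begin{proof}
In the coordinates $y$, the differences $\Phi_k^*\tilde\gamma'-\tilde\gamma$, $\Phi_k^*\Omega'-\Omega$ and $\Phi_k^*\tilde w'-\tilde w$ have $j$-th derivatives bounded by $C|y|^{k-1-j}$, and $d\Phi_k\to R$ as $y\to0$. Let $T$ be an iterated covariant derivative of $\Omega$, of $\tilde w$, or of the curvature of $\tilde\gamma$, and let $T'$ be its primed counterpart. For $k$ large, $\Phi_k^*T'-T\to0$ as $y\to0$. Hence $R^*T'=T$ at $y=0$. These tensors determine the Taylor series of $\tilde\gamma$, $\Omega$ and $\tilde w$ in normal coordinates, so the lemma follows from analyticity.
\end{proof}

In an inverted normal chart, $w\in\cS^{-1}$ and $\gamma-(1+\varphi)\delta\in\cS^{-2}$, where $\varphi$ is homogeneous of degree $-1$. Since $\Ric(\gamma)=O(r^{-4})$, we get $\p^2\varphi=0$, so $\varphi=0$. Now \eqref{eq-Ernst} shows that the first two terms of $w$ are harmonic. The coefficient of $1/r$ is real because $d\theta$ is exact, and it equals $m$. A translation removes the real part of the second term. We obtain
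\be\label{eq-chart}
\gamma-\delta\in\cS^{-2},\qquad w-\frac mr-i\,\frac{J\cdot x}{r^3}\in\cS^{-3}
\ee
for some $J\in\R^3$, the angular momentum. Any two charts in which $\gamma-\delta=O(r^{-2})$ differ by a rigid motion up to $O(r^{-1})$, because the transformation law of the Christoffel symbols shows that the second derivatives of the transition map are $O(r^{-3})$.

\begin{example}\label{ex-Kerr}
For the Kerr metric with parameters $m,\alpha$, let $r+m,\vartheta,\varphi$ be the Boyer--Lindquist coordinates and put $\Sigma=r^2-m^2+\alpha^2$. Then
$$ w=\frac m{r-i\alpha\cos\vartheta},\quad
\gamma=(\Sigma-\alpha^2\sin^2\vartheta)\Big(\frac{dr^2}\Sigma+d\vartheta^2\Big)+\Sigma\sin^2\vartheta\,d\varphi^2 . $$
So \eqref{eq-chart} holds with $|J|=|m\alpha|$, and after a rotation every $J$ occurs. For $J=0$ we use the isotropic form of the Schwarzschild metric,
$$ w_S=m\Big(r+\frac{m^2}{4r}\Big)^{-1},\qquad \gamma_S=\Big(1-\frac{m^2}{4r^2}\Big)^2\delta . $$
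\end{example}

By a {\em change of chart of order $\ell$} we mean pulling back by $x\mapsto x-Y(x)$, with $Y$ homogeneous of degree $-\ell$. Harmonic polynomials are homogeneous and have complex coefficients.

\begin{lma}\label{lma-compare}
Let $(\gamma,w)$ be an end satisfying \eqref{eq-chart}. Let $(\gamma',w')$ be either another such end or the average of $(\gamma,w)$ over the rotations about an axis through the origin. Suppose that $\gamma-\gamma'$ and $w-w'$ belong to $\cS^{-\ell-1}$, where $\ell\ge1$.
\begin{enumerate}
\item[(i)] After a change of chart of order $\ell$ for $(\gamma,w)$,
\be\label{eq-compare}
\gamma-\gamma'\in\cS^{-\ell-2},\qquad w-w'-u\in\cS^{-\ell-2},\qquad u=\frac{P(x)}{r^{2\ell+1}},
\ee
where $P$ is a harmonic polynomial of degree $\ell$.
\item[(ii)] Suppose that $(\gamma',w')$ is an end, $\ell=2$, and $P$ is real. After a further change of chart of order $3$,
$$ \gamma-\gamma'+\frac{mu}r(\delta-dr^2)\in\cS^{-5},\qquad w-w'-u-\frac{P_3}{r^7}\in\cS^{-5}, $$
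where $P_3$ is a harmonic polynomial of degree $3$.
\end{enumerate}
\end{lma}

\begin{proof}
(i) Let $\kappa$ and $u$ be the terms of degree $-\ell-1$ of the two differences. Insert both pairs in \eqref{eq-Ernst} and subtract. The terms of degree $-\ell-3$ are $\Delta u$ and $\Ric'(\kappa)$, where $\Ric'$ is the linearization of $\Ric$ at $\delta$. They vanish if $(\gamma',w')$ is a solution. If it is the average, they are rotation invariant and have mean zero, so again they vanish. In particular $u$ has the stated form.

In dimension three, $\Ric'(\kappa)=0$ means that the linearized curvature of $\kappa$ is zero. Since $\R^3\setminus\{0\}$ is simply connected, $\kappa=\mathcal L_Y\delta$ for some vector field $Y$. Then $(r\p_r+\ell)Y$, with $r\p_r$ acting on components, is a Euclidean Killing field. As $r\p_r+\ell$ is invertible on such fields, there is exactly one choice of $Y$ which is homogeneous of degree $-\ell$. The corresponding change of chart removes $\kappa$ and alters $w$ by an element of $\cS^{-\ell-2}$.

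(ii) Now \eqref{eq-Ernst} gives $\Delta(w-w')=O(r^{-7})$, so the term of degree $-4$ of $w-w'$ is harmonic too. The term $\kappa$ of degree $-4$ of $\gamma-\gamma'$ satisfies
\be\label{eq-kappa}
\Ric'(\kappa)=-2mr^{-2}(dr\otimes du+du\otimes dr).
\ee
For a tensor $2\varphi\,(\delta-dr^2)$, the radial, mixed and tangential parts of $\Ric'$ are
$$ -2\varphi_{rr}-\frac4r\varphi_r,\qquad -d_{S^2}\varphi_r,\qquad
-\Big(\varphi_{rr}+\frac4r\varphi_r+\frac{2\varphi+\Delta_{S^2}\varphi}{r^2}\Big)(\delta-dr^2). $$
Take $\varphi=-mu/(2r)$, which has degree $-4$ and satisfies $\Delta_{S^2}\varphi=-6\varphi$. The three parts become $12mu/r^3$, $-2mr^{-2}d_{S^2}u$ and $0$. So this tensor solves \eqref{eq-kappa}. Its difference from $\kappa$ is removed as in (i).
\end{proof}

By Lemma \ref{lma-compare} with $\ell=1$, we may and will assume for every end that
\be\label{eq-adapted}
\gamma-\gamma_S\in\cS^{-3}
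\ee
in addition to \eqref{eq-chart}. Changes of chart of order $\ell\ge2$ preserve both conditions. Since $Y$ is unique, the resulting form of the Kerr metric is still invariant under the rotations about $J$.

We turn to light rays. The $2$-form $d\theta$ is $O(r^{-3})$. We always choose $t$ so that
\be\label{eq-gauge}
\theta_j(x)=-\int_1^\infty \lambda\,x^i(d\theta)_{ij}(\lambda x)\,d\lambda .
\ee
This choice commutes with rotations. For $E>0$ the covector $-E\,dt+p_i\,dx^i$ is null exactly when $E=H(x,p)$, where $H>0$ is defined by
\be\label{eq-H}
H=f\,|p+H\theta|_\gamma .
\ee
Null geodesics, parametrized by $t$, are the orbits of the Hamiltonian $H$. The derivative of a function $G(x,p)$ along them is
$$ \{H,G\}=\p_pH\cdot\p_xG-\p_xH\cdot\p_pG . $$
Our functions of $(x,p)$ are positively homogeneous in $p$. Estimates $O(r^s)$ are meant on $|p|=1$ and hold for all $p$-derivatives as well. The words {\em degree}, {\em even} and {\em odd} refer to the variable $x$ unless we say otherwise. A bracket of terms of degrees $j$ and $k$ has degree $j+k-1$, and its parity is opposite to that of their product. A change of chart of order $\ell$ alters a function which is $O(r^s)$ by $O(r^{s-\ell-1})$.

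Put $L=x\times p$. For $z\in\R^3$, the operator $\cR_z=\{z\cdot L,\cdot\}$ generates the rotations of $(x,p)$ about $z$. For a harmonic polynomial $P$ of degree $\ell$ and $u=P/r^{2\ell+1}$, set
$$ P_z=z\cdot(x\times\nabla P),\qquad h_P=-2|p|\re u-\frac2\ell\,p\cdot(x\times\nabla\im u). $$
Then $P_z$ is harmonic, $\cR_zh_P=h_{P_z}$, and $h_P$ has degree $-\ell-1$ and parity $(-1)^\ell$.

Suppose that two ends satisfy \eqref{eq-compare}. From
\be\label{eq-diff}
(f+i\psi)-(f'+i\psi')=-\frac{2(w-w')}{(1+w)(1+w')}
\ee
and \eqref{eq-gauge}, the leading terms of $f-f'$ and $\theta-\theta'$ are $-2\re u$ and $-\frac2\ell\, x\times\nabla\im u$. So \eqref{eq-H} gives
\be\label{eq-H-diff}
H-H'=h_P+O(r^{-\ell-2}).
\ee
If instead \eqref{eq-compare} holds with a pair $(\gamma',w')$ which is invariant under the rotations about $n$, the same computation applied to the Lie derivative of $(\gamma,w)$ gives
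\be\label{eq-H-rot}
\cR_nH=h_{P_n}+O(r^{-\ell-2}).
\ee
The Schwarzschild Hamiltonian is $H_S=|p|/\nu$, where
\be\label{eq-nu}
\nu^2=\frac{(1+m/2r)^6}{(1-m/2r)^2}=1+\frac{4m}r+\frac{15m^2}{2r^2}+O(r^{-3}).
\ee
By \eqref{eq-adapted} and \eqref{eq-H-diff} with $P=iJ\cdot x$, every end satisfies
\be\label{eq-H-J}
H=H_S+h_J+O(r^{-3}),\qquad h_J=\frac{2J\cdot L}{r^3}.
\ee
Consequently
\be\label{eq-motion}
\{H,p\}=-\frac{2m|p|\,x}{r^3}+O(r^{-3}),\qquad \{H,L\}=\frac{2J\times L}{r^3}+O(r^{-3}).
\ee

Finally, let $(e_1,e_2,e_3)$ be a positive orthonormal frame and $b>0$. We write
$$ I[F]=\int_{-\infty}^\infty F(be_1+se_2,\,e_2)\,ds,\qquad \mu=e_1+ie_3 . $$
On this line $L=be_3$. Up to positive factors, $\mu$ runs through the cone $\{\mu\cdot\mu=0\}$ in $\C^3\setminus\{0\}$, and rotating the frame about $e_2$ multiplies $\mu$ by a phase. The {\em flip} $(e_1,e_2,e_3)\mapsto(-e_1,e_2,-e_3)$ preserves $I[F]$ if $F$ is even and changes its sign if $F$ is odd.

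\begin{lma}\label{lma-lines}
Let $P$ be a harmonic polynomial of degree $\ell\ge1$, let $a$ be a real symmetric matrix, and put $\beta_\ell=4(\ell-1)!/(2\ell-1)!!$. Then
\begin{align}
I[h_P]&=-\beta_\ell\,b^{-\ell}\re P(\mu),\label{eq-I1}\\
I[\{h_P,a(L,L)\}]&=2\beta_\ell\,b^{1-\ell}\re\big[e_3\cdot a(\mu\times\nabla P(\mu))\big].\label{eq-I2}
\end{align}
\end{lma}

\begin{proof}
First let $P$ be real. We have $(2\ell-1)!!\,u=(-1)^\ell P(\p)r^{-1}$, and the integral of $\nabla r^{-1}$ over the line $x+\R e_2$ is $-2\nabla\log|\mu\cdot x|$. Therefore
$$ \int_{-\infty}^\infty u(x+se_2)\,ds=\tfrac12\beta_\ell\re\big[P(\mu)(\mu\cdot x)^{-\ell}\big]. $$
The operator $\frac1\ell\,e_2\cdot(x\times\nabla)$ commutes with this integration and multiplies $(\mu\cdot x)^{-\ell}$ by $i$. This gives \eqref{eq-I1} for $P$ and for $iP$, hence in general. On the line, $\{h_P,a(L,L)\}=-2h_{P_z}$ with $z=b\,ae_3$, and \eqref{eq-I2} follows.
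\end{proof}

We will use repeatedly that a harmonic polynomial which vanishes on the cone is divisible by $r^2$ and hence is zero.

\section{Quadratic integrals on an asymptotically flat end}

In this section we fix an end satisfying \eqref{eq-chart} and \eqref{eq-adapted}. A function $K(x,p)$ is called {\em quadratic} if it is a quadratic form in $(p,H)$ with coefficients depending smoothly on $x$. It is a {\em quadratic integral} if moreover $\{H,K\}=0$. Evaluation on null covectors identifies the $\p_t$-invariant elements of $\mathcal K$ with the quadratic integrals.

By \eqref{eq-H}, $H^2=q_2+Hq_1$, where $q_2=|p|^2+O(r^{-1})$ is a quadratic form and $q_1=O(r^{-2})$ is a linear form in $p$. So a quadratic function can be written as $K=A+HB$, with $A$ a quadratic form and $B$ a linear form in $p$. In flat space, where $H=|p|$, it is an integral if and only if $A$ is a Killing tensor and $B$ is a Killing vector of $\R^3$. These are polynomials in $p$ and $L$ (see \cite{Thompson}). Thus the {\em flat integrals} are sums of the following terms, of degrees $2$, $1$ and $0$:
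\be\label{eq-flat}
a(L,L),\qquad L\cdot Tp+|p|\,z\cdot L,\qquad c(p,p)+|p|\,d\cdot p .
\ee
Here $a$, $c$ are real symmetric matrices, $T$ is a trace free matrix, and $z,d\in\R^3$.

The next lemma is modeled on Lemma 3.1 and Proposition 3.1 of \cite{MT}.

\begin{lma}\label{lma-growth}
Let $K$ be quadratic.
\begin{enumerate}
\item[(i)] If $\{H,K\}=O(r^{s-1})$ with $s>2$, then $K=O(r^s)$.
\item[(ii)] Let $j\le2$ be an integer. If $K=O(r^{j+1/2})$ and $\{H,K\}=O(r^{j-3/2})$, then $K=K_j+O(r^{j-1/2})$, where $K_j$ is a flat integral of degree $j$. In particular $K_j=0$ if $j<0$.
\item[(iii)] If $\{H,K\}=0$ and $K=O(r^{-1/2})$, then $K=0$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $U(x)$ be the vector of coefficients of $A$ and $B$. Since
$$ K(x,p)-K(x,-p)=\big(H(x,p)+H(x,-p)\big)B(x,p), $$
we have $K=O(r^s)$ if and only if $U=O(r^s)$. Next,
\begin{align*}
(2H-q_1)\{H,K\}={}&\big(\{q_2,A\}+q_2\{q_1,B\}\big)\\
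&+H\big(\{q_2,B\}+\{q_1,A\}+q_1\{q_1,B\}\big).
\end{align*}
The two parentheses are a cubic and a quadratic form in $p$, and they can be separated in the same way. So $\{H,K\}=O(r^{s-1})$ implies
\be\label{eq-DU}
\mathcal DU=O(r^{-1})\,\p U+O(r^{-2})\,U+O(r^{s-1}),
\ee
where $\mathcal DU$ consists of the coefficients of $p\cdot\p_xA$ and $p\cdot\p_xB$. There is no flat integral of degree $3$. Hence the third derivatives of any $U$ are fixed linear combinations of the second derivatives of $\mathcal DU$. Differentiate \eqref{eq-DU} twice and absorb the term $O(r^{-1})\p^3U$ to get
\be\label{eq-prolong}
\p^3U=\sum_{i=0}^2O(r^{i-4})\,\p^iU+O(r^{s-3}).
\ee

(i) Take $0<\e<s-2$ and $\Psi=(\e^2r^{-2}U,\ \e r^{-1}\p U,\ \p^2U)$. Along radial lines,
$$ r\p_r|\Psi|\le(\e+Cr^{-1})|\Psi|+Cr^{s-2}. $$
Gr\"onwall's inequality gives $|\Psi|\le Cr^{s-2}$. The higher derivatives are estimated by differentiating \eqref{eq-prolong}.

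(ii) By \eqref{eq-DU}, $\mathcal DU=O(r^{j-3/2})$, so $\p^3U=O(r^{j-7/2})$. A function whose gradient is $O(r^{s-1})$, $s\ne0$, is a constant plus $O(r^s)$. Using this three times, we find that $U$ is a polynomial plus $O(r^{j-1/2})$. The polynomial has degree at most $j$, and its part of degree $j$ is annihilated by $\mathcal D$ because $\mathcal DU=O(r^{j-3/2})$.

(iii) By (ii), $U=O(r^{-k})$ for all $k$. The last term in \eqref{eq-prolong} is now absent, so $|r\p_r\Psi|\le C|\Psi|$ (with $\e=1$, say). A nonzero $\Psi$ cannot then decay faster than $r^{-C}$.
\end{proof}

\begin{lma}\label{lma-test}
\begin{enumerate}
\item[(i)] Let $j$ be an integer. Suppose that $D=O(r^{j-1/2})$ and $\{H,D\}=F+O(r^{j-5/2})$, where $F$ is homogeneous of degree $j-2$. Then $I[F]=0$ if $j\le0$, and $I[\p_x^jF]=0$ if $j>0$.
\item[(ii)] Let $k\ge2$ be an integer. Suppose that $D=O(r^{-1/2})$ differs from a quadratic function by $O(r^{1-k})$, and that $\{H,D\}=F+O(r^{-k-1})$ with $F$ homogeneous of degree $-k$. Then $I[F]=0$.
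\end{enumerate}
\end{lma}

\begin{proof}
(i) Since $H-|p|=O(r^{-1})$, we have $p\cdot\p_xD=F+O(r^{j-5/2})$ on $|p|=1$. If $j\le0$, integration along the line gives $|I[F]|\le Cb^{j-3/2}$. But $I[F]$ is a constant times $b^{j-1}$, so it vanishes. If $j>0$, differentiate $j$ times first.

(ii) Lemma \ref{lma-growth} (ii), applied to the quadratic function with $j=-1,\dots,2-k$, gives $D=O(r^{3/2-k})$. Now use (i) with $j=2-k$.
\end{proof}

By Lemma \ref{lma-growth}, a quadratic integral satisfies $K=a(L,L)+O(r^{3/2})$. We call $a$ its {\em leading matrix}. The mass first enters at the next order.

\begin{prop}\label{prop-first}
The leading matrix $a$ of a quadratic integral $K$ is invariant under the rotations generated by $J$, and there are $\zeta,z\in\R^3$ with
$$ K=a(L,L)+\zeta\cdot(p\times L)+|p|\,z\cdot L+O(r^{1/2}). $$
\end{prop}

\begin{proof}
By \eqref{eq-motion}, $\{H,a(L,L)\}=O(r^{-1})$. So Lemma \ref{lma-growth} (ii) provides $T$ and $z$ such that
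$$ D=K-a(L,L)-L\cdot Tp-H\,z\cdot L=O(r^{1/2}). $$
Again by \eqref{eq-motion}, $\{H,D\}=F+O(r^{-2})$, where
\be\label{eq-F}
F=r^{-3}\big(2m|p|\,L\cdot Tx-4a(L,J\times L)\big).
\ee
Since $L$ is constant on lines, $I[F]$ converges. Using $\int r^{-3}ds=2b^{-2}$ and writing $g(v)=a(v,J\times v)$, we get
\be\label{eq-IF}
I[F]=4m\,e_3\cdot Te_1-8g(e_3).
\ee
By Lemma \ref{lma-test} (i) with $j=1$, $I[F]$ is unchanged when the line is translated, so it depends only on $e_2$. Comparing the frames $(e_1,e_2,e_3)$ and $(e_3,e_2,-e_1)$ gives
$$ m\,(e_3\cdot Te_1+e_1\cdot Te_3)=2g(e_3)-2g(e_1) $$
for all orthonormal pairs $e_1,e_3$. Under $e_3\mapsto-e_3$ only the left side changes sign, so both sides vanish. As $m\ne0$ and $T$ is trace free, $T$ is antisymmetric. Also $g$ is constant on the unit sphere, and it vanishes at the eigenvectors of $a$. Hence $g=0$, which is the asserted invariance.
\end{proof}

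For the rest of this section $(\gamma',w')$ is the Kerr end with the same $m$ and $J$, and $H'$ is its Hamiltonian. By Lemma \ref{lma-compare} we may assume that \eqref{eq-compare} holds with $\ell=2$ and
$$ P(x)=x\cdot Mx, $$
where $M$ is a complex trace free symmetric matrix. If $J=0$, let $\cQ'$ be the span of $H'^2$, $H'L_i$ and $L_iL_j$. If $J\ne0$, let $\cQ'$ be the span of $H'^2$, $H'J\cdot L$, $(J\cdot L)^2$ and Carter's constant. In the coordinates of Example \ref{ex-Kerr} the latter is
$$ p_\vartheta^2+\big(p_\varphi/\sin\vartheta-\alpha H'\sin\vartheta\big)^2=|L|^2+O(r). $$
All elements of $\cQ'$ are quadratic integrals of $H'$. We denote the trace free part of a matrix $a$ by $a^\circ$ and its adjugate by $\adj a$.

\begin{prop}\label{prop-second}
Let $K$ be a quadratic integral with leading matrix $a$. There are $K'\in\cQ'$ and a real trace free symmetric matrix $c$ such that
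\be\label{eq-KK}
K-K'=c(p,p)+O(r^{-1/2}).
\ee
Moreover:
\begin{enumerate}
\item[(i)] if $a=\lambda\Id$, then $3mc=2\lambda M$;
\item[(ii)] if $a^\circ\ne0$, then $M=\tau a^\circ$ and $3mc=-2\tau(\adj a)^\circ$ for some $\tau\in\C$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the Runge--Lenz vector $\cA=p\times L-2mH^2x/r$. In the Schwarzschild case Hamilton's equations are $\dot x=p/(\nu^2H)$ and $\dot p=H\nabla\nu^2/(2\nu^2)$, and they give
$$ \{H,\cA\}=\frac{H}{2\nu^2}\Big(\p_r\nu^2+\frac{4m}{r^2}\Big)\frac{x\times L}r . $$
In general, therefore, \eqref{eq-nu} and \eqref{eq-H-J} yield
\be\label{eq-RL}
\{H,\cA\}=-\frac{15m^2|p|}{2r^4}\,x\times L+\{h_J,p\times L\}+O(r^{-3}).
\ee

By Proposition \ref{prop-first} some $K'\in\cQ'$ has leading matrix $a$. It differs by $O(r^{-1})$ from a function which is quadratic with respect to $H$, and by \eqref{eq-H-diff}
$$ \{H,K-K'\}=-\{H-H',K'\}=-\{h_P,a(L,L)\}+O(r^{-3}). $$
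Apply Proposition \ref{prop-first} to $K$ and to $K'$, and then Lemma \ref{lma-growth} (ii) with $j=0$. We obtain
\be\label{eq-expand}
K-K'=\zeta\cdot\cA+H\,z\cdot L+\lambda_0H^2+c(p,p)+H\,d\cdot p+D,
\ee
with $c$ trace free and $D=O(r^{-1/2})$. By \eqref{eq-motion} and \eqref{eq-RL}, $-\{H,D\}$ equals
\begin{align*}
&-\frac{15m^2|p|}{2r^4}\,\zeta\cdot(x\times L)+\{h_J,\zeta\cdot(p\times L)\}+\{h_P,a(L,L)\}\\
&\qquad+\frac{2|p|}{r^3}\Big((z\times J)\cdot L-2m\,c(p,x)-m|p|\,d\cdot x\Big)
\end{align*}
up to $O(r^{-3})$. By Lemma \ref{lma-test} (i), $I$ vanishes on this expression. The first term is even and the others are odd. Using the flip, we see that $I$ vanishes on the first term alone. Its value there is $\frac{15\pi}4m^2b^{-1}\zeta\cdot e_2$, so $\zeta=0$. By \eqref{eq-I2} and $\beta_2=\frac43$, the remaining terms give
\be\label{eq-algebra}
\tfrac43\re\big[e_3\cdot a(\mu\times M\mu)\big]=\re\big[2m\,e_2\cdot c\mu+(md+i\,z\times J)\cdot\mu\big].
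\ee

Write $e_3=(\mu-\bar\mu)/2i$ and multiply $\mu$ by a phase. The only term of frequency three in \eqref{eq-algebra} must vanish, that is,
$$ a\mu\cdot(\mu\times M\mu)=0\quad\text{on the cone}. $$
Suppose $a^\circ\ne0$. The vector field $V=\mu\times a\mu$ is tangent to the cone, and it annihilates both $a(\mu,\mu)$ and $P(\mu)$. As $V\cdot V=-a(\mu,\mu)^2$, the fields $V$ and $\mu$ span the tangent space of the cone wherever $a(\mu,\mu)\ne0$. Hence $P(\mu)/a(\mu,\mu)$ is locally constant there. The cone is irreducible, so $M=\tau a^\circ$ for some $\tau\in\C$. By diagonalizing $a$ one checks that $a(\mu\times a\mu)=-\mu\times(\adj a)\mu$.

It follows that in every case $a(\mu\times M\mu)=\mu\times C\mu$, where $C=\lambda M$ in case (i) and $C=-\tau(\adj a)^\circ$ in case (ii). Since $e_3\times\mu=e_2$ and the phase of $\mu$ is arbitrary, \eqref{eq-algebra} becomes
$$ e_2\cdot(\tfrac43C-2mc)\mu=(md+i\,z\times J)\cdot\mu . $$
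As functions of the frame, the two sides are matrix coefficients of the irreducible representations of $SO(3)$ of dimensions $5$ and $3$. So both are zero, and $2C=3mc$, $d=0$, $z\times J=0$. The last equation shows that $H'z\cdot L+\lambda_0H'^2\in\cQ'$. Adding this to $K'$ turns \eqref{eq-expand} into \eqref{eq-KK}.
\end{proof}

\begin{remark}
For $a=\Id$ and $M$ real and axisymmetric, the relation $3mc=2M$ is the one satisfied by the integral of the Newtonian problem of two fixed centers. To exclude it we have to go one order further.
\end{remark}

\begin{prop}\label{prop-quad}
In Proposition \ref{prop-second} one has $c=0$. If $a$ has rank at least two, then also $M=0$.
\end{prop}

\begin{proof}
If $a$ has rank at most one, then $\adj a=0$ and $c=0$. Let the rank be at least two. Then $\lambda\ne0$ in case (i) and $(\adj a)^\circ\ne0$ in case (ii). Hence $M$ is real, and it suffices to show that $c=0$.

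\medskip
{\it Step 1. The equation to the next order.} Use the chart of Lemma \ref{lma-compare} (ii); this does not affect \eqref{eq-KK}. In \eqref{eq-diff} we have $(1+w)^{-1}(1+w')^{-1}=1-2m/r+O(r^{-2})$. So, apart from the contribution of $P_3$ and up to $O(r^{-5})$,
$$ f-f'=-2\Big(1-\frac{2m}r\Big)u,\qquad\theta-\theta'=0,\qquad\gamma-\gamma'=-\frac{mu}r(\delta-dr^2). $$
By \eqref{eq-H}, $H-H'=k_P+h_{P_3}+O(r^{-5})$, where
$$ k_P=-H_S\,\frac{P(x)}{r^5}\Big(2-\frac{m|L|^2}{2r^3|p|^2}\Big). $$
Let $D=K-K'$. Then $\{H_S,D\}=-\{H-H',K\}-\{H'-H_S,D\}$. By Proposition \ref{prop-first}, $K=a(L,L)+K_1+O(r^{1/2})$ with $K_1$ linear in $x$. Together with \eqref{eq-H-J} and \eqref{eq-KK} this gives
\be\label{eq-next}
\{H_S,D\}=-\{k_P,a(L,L)\}-F+O(r^{-7/2}),
\ee
where
$$ F=\{h_{P_3},a(L,L)\}+\{h_P,K_1\}+\{h_J,c(p,p)\} $$
is even and homogeneous of degree $-3$.

\medskip
{\it Step 2. Schwarzschild light rays.} For large $b$ consider the orbit of $H_S$ with $H_S=1$ and $L=be_3$ whose closest point to the origin lies in the direction $e_1$. Write
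$$ x=r(\cos\phi\,e_1+\sin\phi\,e_2),\qquad\sigma=b/r,\qquad\e=m/b . $$
Along it $|p|=\nu$, $dt=\nu^2r^2b^{-1}d\phi$ and $(d\sigma/d\phi)^2+\sigma^2=\nu^2$. By \eqref{eq-nu},
$$ \frac{d^2\sigma}{d\phi^2}+\sigma=2\e+\tfrac{15}2\e^2\sigma+O(\e^3),\qquad\sigma(0)=1+2\e+O(\e^2). $$
The solution is even in $\phi$, depends smoothly on $\e$, and satisfies
$$ \sigma=2\e+\big(1+O(\e^2)\big)\cos\big((1-\tfrac{15}4\e^2)\phi\big)+O(\e^3). $$
So the ray reaches infinity at $\phi=\pm(\pi+\Theta)/2$, where
\be\label{eq-Theta}
\Theta=4\e+\frac{15\pi}4\e^2+O(\e^3)
\ee
is the classical deflection angle \cite{ES}. The limits of $p$ at $t=\pm\infty$ are $\cos(\Theta/2)e_2\mp\sin(\Theta/2)e_1$. By \eqref{eq-KK},
\be\label{eq-left}
\int\{H_S,D\}\,dt=-2\sin\Theta\;c(e_1,e_2).
\ee

Along the ray, $\{k_P,a(L,L)\}=-2b\,k_{P_z}$ with $z=ae_3$. In both cases of Proposition \ref{prop-second},
$$ P_z(e_3)=2\,ae_3\cdot(e_3\times Me_3)=0 . $$
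Put $W=P_z(e_1)=2\,ae_3\cdot(e_1\times Me_1)$. Since $P_z$ is harmonic, $P_z(e_2)=-W$. Thus $P_z(x/r)$ equals $W\cos2\phi$ plus a multiple of $\sin2\phi$. The latter does not contribute to the integral, because $\sigma$ is even in $\phi$. Hence
$$ \int\{k_P,a(L,L)\}\,dt=\frac{2W}b\int\Big(2\nu^2\sigma-\frac\e2\sigma^4\Big)\cos2\phi\,d\phi . $$
The expression in parentheses equals
$$ 2\cos\phi+\e\big(4+8\cos^2\phi-\tfrac12\cos^4\phi\big)+O(\e^2). $$
It is $O(\e)$ where $|\phi|=\pi/2+O(\e)$, so we may integrate over $|\phi|\le\pi/2$ with an error $O(\e^2)$. On this interval the integrals of $\cos2\phi$ against $1$, $\cos\phi$, $\cos^2\phi$ and $\cos^4\phi$ are $0$, $\frac23$, $\frac\pi4$ and $\frac\pi4$. Therefore
\be\label{eq-right}
\int\{k_P,a(L,L)\}\,dt=\frac{2W}b\Big(\frac43+\frac{15\pi}8\e+O(\e^2)\Big).
\ee

\medskip
{\it Step 3. Comparison.} In the variable $\phi$ one sees that $\int F\,dt=I[F]+O(b^{-3})$ and $\int r^{-7/2}dt=O(b^{-5/2})$. So \eqref{eq-next}--\eqref{eq-right} give
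$$ \Big(\frac{4m}b+\frac{15\pi m^2}{4b^2}\Big)c(e_1,e_2)=\Big(\frac4{3b}+\frac{15\pi m}{8b^2}\Big)W+\frac12I[F]+O(b^{-5/2}). $$
The flip changes the signs of $c(e_1,e_2)$ and $W$ and preserves $I[F]$. Subtracting the flipped equation removes $I[F]$. The coefficients of $b^{-1}$ and $b^{-2}$ then yield, respectively,
$$ W=3m\,c(e_1,e_2)\qquad\text{and}\qquad W=2m\,c(e_1,e_2). $$
As $m\ne0$, $c(e_1,e_2)=0$ for all orthonormal pairs. Since $c$ is trace free, $c=0$.
\end{proof}

\section{Rigidity of ends with a conformal Killing tensor}

We keep the notation of Section 3. From here on we only make changes of chart of order at least two. They alter a quadratic integral by $O(r^{-1})$, so they preserve its leading matrix and any formula for it with error $O(r^{-1/2})$.

\begin{lma}\label{lma-higher}
Suppose that the end and the Kerr end with the same $m$ and $J$ satisfy \eqref{eq-compare} for some $\ell\ge2$. If $a$ is the leading matrix of a quadratic integral $K$, then $P_z=0$ for every $z$ in the range of $a$.
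\end{lma}

\begin{proof}
For $\ell=2$ this follows from Proposition \ref{prop-quad} if $a$ has rank at least two, and from Proposition \ref{prop-second} (ii) if $a$ has rank one.

Let $\ell\ge3$. By the same propositions, $D=K-K'=O(r^{-1/2})$ for some $K'\in\cQ'$. By \eqref{eq-H-diff}, $D$ differs from a quadratic function by $O(r^{1-\ell})$, and
$$ \{H,D\}=-\{h_P,a(L,L)\}+O(r^{-\ell-1}). $$
Lemma \ref{lma-test} (ii) and \eqref{eq-I2} give $\re[e_3\cdot a(\mu\times\nabla P(\mu))]=0$. Taking the part of frequency $\ell-1$ in the phase of $\mu$, we get
$$ \bar\mu\cdot a(\mu\times\nabla P(\mu))=0\quad\text{on the cone}. $$
Substitute $\mu=(1-s^2,\,i(1+s^2),\,2s)$, $s\in\C$. The result is a polynomial identity in $s$ and $\bar s$, and the components of $\bar\mu$ are linearly independent polynomials in $\bar s$. Hence $a(\mu\times\nabla P(\mu))=0$ on the cone. For $z$ in the range of $a$, the harmonic polynomial $P_z$ therefore vanishes on the cone and is zero.
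\end{proof}

\begin{thm}\label{thm-Kerr}
If the leading matrix of some quadratic integral has rank at least two, then the end is isometric near infinity to a Kerr spacetime.
\end{thm}

\begin{proof}
A harmonic polynomial of positive degree which is invariant under the rotations about two different axes is $SO(3)$-invariant, hence zero. So Lemmas \ref{lma-compare} (i) and \ref{lma-higher} show by induction that, for each $k$, finitely many changes of chart achieve $\gamma-\gamma',\,w-w'\in\cS^{-k}$. These changes are the identity up to $O(r^{-1})$. By Lemma \ref{lma-analytic}, there is an orientation preserving diffeomorphism near infinity which carries $(\gamma,w)$ to $(\gamma',w')$. The two forms $\theta$ then differ by a closed, hence exact, form, so the spacetimes are isometric.
\end{proof}

Next let the leading matrix of $K$ have rank at most one, say $a=\lambda_2\,n\otimes n$ with $|n|=1$. By Propositions \ref{prop-first}--\ref{prop-quad} and the definition of $\cQ'$,
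\be\label{eq-low}
K=\lambda_2(n\cdot L)^2+H\,z\cdot L+\lambda_0H^2+D,\qquad D=O(r^{-1/2}),
\ee
where $\lambda_2\,n\times J=z\times J=0$. The function $D$ is quadratic, and
\be\label{eq-low-D}
\{H,D\}=2\lambda_2(n\cdot L)\,\cR_nH+H\,\cR_zH .
\ee
If $\lambda_2=0$ and $z=0$, then $K=\lambda_0H^2$ by Lemma \ref{lma-growth} (iii). If $\lambda_2=0$ and $z\ne0$, we take $n=z/|z|$.

\begin{prop}\label{prop-axis}
If $\lambda_2\ne0$ or $z\ne0$ in \eqref{eq-low}, then $\bg$ has a Killing vector field which commutes with $\p_t$, projects to a rotation of $(N,\gamma)$, and has conserved quantity $n\cdot L+O(1)$.
\end{prop}

\begin{proof}
{\it Case 1. $z$ is a multiple of $n$.} We claim that for every $\ell$ there is a chart in which $(\gamma,w)$ is invariant under the rotations about $n$ modulo $\cS^{-\ell-1}$. For $\ell=2$ this holds by \eqref{eq-chart} and \eqref{eq-adapted}. If $\lambda_2\ne0$, it holds for $\ell=3$ by Proposition \ref{prop-second} (ii).

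Assume the claim for some $\ell\ge2$, with $\ell\ge3$ if $\lambda_2\ne0$. Apply Lemma \ref{lma-compare} (i) to the average of $(\gamma,w)$ over these rotations. By \eqref{eq-H-rot} and \eqref{eq-low-D}, the leading term of $\{H,D\}$ is $2\lambda_2(n\cdot L)h_{P_n}$ if $\lambda_2\ne0$, and $|z||p|\,h_{P_n}$ otherwise. In both cases Lemma \ref{lma-test} (ii) and \eqref{eq-I1} show that $\re P_n(\mu)=0$ for a dense set of frames, hence for all frames. So $P_n=0$, which proves the claim for $\ell+1$.

Now apply Lemma \ref{lma-analytic} to the end and itself. It shows that $(\gamma,w)$ is invariant under the rotations about $n$ in the inverted normal chart from which our charts were obtained. Their generator $\eta$ equals $n\times x+O(1)$ in our charts. The form $\mathcal L_\eta\theta$ is closed and $O(r^{-2})$, so it equals $-d\chi$ with $\chi=O(r^{-1})$. Then $\eta+\chi\p_t$ is the required Killing vector field.

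\medskip
{\it Case 2. $z$ is not a multiple of $n$.} Then $\lambda_2\ne0$ and $J=0$. We show that the end is Schwarzschild. As in Theorem \ref{thm-Kerr}, it suffices to prove that $P=0$ whenever \eqref{eq-compare} holds with $(\gamma',w')=(\gamma_S,w_S)$ and $\ell\ge2$.

By Lemma \ref{lma-higher}, $P_n=0$. So $(\gamma,w)$ is invariant under the rotations about $n$ modulo $\cS^{-\ell-2}$. Apply Lemma \ref{lma-compare} (i) to its average, with $\ell+1$ in place of $\ell$. This preserves \eqref{eq-compare} and provides a harmonic polynomial $Q$ of degree $\ell+1$ such that
$$ \cR_nH=h_{Q_n}+O(r^{-\ell-3}),\qquad\cR_zH=h_{P_z}+O(r^{-\ell-2}). $$
By \eqref{eq-low-D}, Lemma \ref{lma-test} (ii) and \eqref{eq-I1},
$$ 2\lambda_2\beta_{\ell+1}(n\cdot e_3)\re Q_n(\mu)+\beta_\ell\re P_z(\mu)=0 . $$
The part of frequency $\ell+2$ gives $(n\cdot\mu)Q_n(\mu)=0$ on the cone. Hence $Q_n=0$, and then $P_z=0$. Together with $P_n=0$ this forces $P=0$.
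\end{proof}

It remains to exclude time dependent tensors. The next proposition plays the role that the exclusion of unbounded static potentials has in \cite{MT}.

\begin{prop}\label{prop-time}
Every element of $\mathcal K$ is invariant under $\p_t$.
\end{prop}

\begin{proof}
An element of $\mathcal K$ is a family $K_t$ of quadratic functions with $\p_tK_t+\{H,K_t\}=0$. This is a first order linear system for the coefficient vector $U(t,x)$. Its coefficients do not depend on $t$, and as $r\to\infty$ they tend, with all derivatives, to the constant coefficients of the system in Minkowski space. There, all trace free conformal Killing tensors of rank two are polynomials of degree at most four (see \cite{Eastwood}). As in the derivation of \eqref{eq-prolong}, it follows that for large $r$ the fifth derivatives of $U$ are linear combinations of the lower ones, with coefficients that are independent of $t$ and tend to zero.

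So a solution is determined by its $4$-jet $\Psi$ at any one point, and $\dim\mathcal K<\infty$. Moreover $\p_t\Psi=Z(x)\Psi$, where $Z(x)$ tends to a nilpotent matrix. An eigenvalue of $\p_t$ on $\mathcal K\otimes\C$ is an eigenvalue of $Z(x)$ for all large $x$, so it is zero. Thus $\p_t$ is nilpotent on $\mathcal K$. If it were not zero, $\mathcal K$ would contain an element $G-tK$, with $K\neq0$ a quadratic integral and $G$ a quadratic function. This means that
\be\label{eq-G}
\{H,G\}=K .
\ee
We show that \eqref{eq-G} implies $K=0$.

By Lemma \ref{lma-growth} (i), $G=A+HB=O(r^{7/2})$. The part of \eqref{eq-G} which is even in $p$ gives $p\cdot\p_xB=a(L,L)+O(r^{3/2})$. Write $p\cdot\p_xB=S_{ij}p_ip_j$ with $S$ symmetric. Then $\p_2^2S_{11}+\p_1^2S_{22}-2\p_1\p_2S_{12}=0$, while the same expression formed from $a(L,L)$ equals $6a_{33}$. The axes are arbitrary, so $a=0$.

Hence \eqref{eq-low} holds with $\lambda_2=0$. Put $G_1=G-(x\cdot p)(z\cdot L+\lambda_0H)$, which is quadratic. Since
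$$ \{H,x\cdot p\}=H-x\cdot\p_xH=H-\frac{2m|p|}r+O(r^{-2}), $$
we have
\be\label{eq-G1}
\{H,G_1\}=\frac{2m|p|\,z\cdot L}r+O(r^{-1/2}).
\ee
By Lemma \ref{lma-growth}, $G_1-a_1(L,L)=O(r^{3/2})$ for some $a_1$, and this difference also satisfies \eqref{eq-G1}. Lemma \ref{lma-test} (i) with $j=2$, applied to the second derivative in the direction $e_1$, gives
$$ 0=2m\,z\cdot e_3\int\p_b^2\Big(\frac b{\sqrt{b^2+s^2}}\Big)ds=-\frac{4m\,z\cdot e_3}b . $$
So $z=0$ and $K=\lambda_0H^2$.

Now $\{H,G_1\}=2m\lambda_0|p|^2/r+O(r^{-2})$. As in the proof of Proposition \ref{prop-first}, we subtract from $G_1$ its terms of degrees $2$ and $1$. We obtain a function $D=O(r^{1/2})$ with
$$ \{H,D\}=\frac{2m\lambda_0|p|^2}r+F+O(r^{-2}), $$
where $F$ has the form \eqref{eq-F}. By \eqref{eq-IF}, $I[F]$ does not depend on $b$. So Lemma \ref{lma-test} (i) with $j=1$, applied to the derivative in the direction $e_1$, gives $-4m\lambda_0/b=0$. Hence $K=0$.
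\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm-dim}]
By Proposition \ref{prop-time}, $\mathcal K$ is the space of quadratic integrals. If the end is Kerr, then Propositions \ref{prop-second} and \ref{prop-quad} and Lemma \ref{lma-growth} (iii) give $\mathcal K=\cQ'$. This is (i) if $J=0$ and (ii) if $J\ne0$.

Suppose that the end is not Kerr and that (iv) fails. By Theorem \ref{thm-Kerr}, every leading matrix has rank at most one. By Proposition \ref{prop-axis} there is a rotational Killing vector field with conserved quantity $\Gamma_n=n\cdot L+O(1)$. The unit vector $n$ is unique up to sign, since for two different axes the leading matrix of $\Gamma_n^2+\Gamma_{n'}^2$ would have rank two.

Let $K\in\mathcal K$. By Proposition \ref{prop-axis} and the uniqueness of $n$, its leading matrix is a multiple of $n\otimes n$. After subtracting a multiple of $\Gamma_n^2$ we have \eqref{eq-low} with $\lambda_2=0$. For the same reason $z$ is then a multiple of $n$. After subtracting a multiple of $H\Gamma_n$ we have $z=0$, and what remains is a multiple of $H^2$. This is (iii).
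\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
In cases (i), (iii) and (iv) of Theorem \ref{thm-dim}, every conformal Killing tensor is reducible for large $r$. So (ii) holds.
\end{proof}

\begin{remark}
The restriction to rank two is used in \eqref{eq-flat}. For higher rank the flat integrals have higher degree and can compensate moments beyond the quadrupole. We make no claim about that case, nor about ends of zero mass.
\end{remark}

\end{document}
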